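\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Om}{\varOmega}
\newcommand{\LO}{L^2(\varOmega,m)}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\axi}{A^{\xi}_{\varphi}}

\begin{document}

\title[Absence of sharp rings]{Constancy of local intensities and absence of
sharp rings for self-similar tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-similar tilings whose tiles have uniformly distributed
orientations. Their diffraction is rotation invariant and has been expected to
contain sharp rings, that is, spheres of positive intensity. We show that a
sharp ring would obey a Bombieri/Taylor type law which only Bragg peaks can
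obey. It follows that no such tiling of the plane has a sharp ring, whatever its
tiles, angles and inflation factor.

In higher dimensions we obtain the same conclusion for convex tiles if the
orientations have a spectral gap. There we also prove that the radial
distribution of the intensity is H\"older continuous. This applies to the
quaquaversal tiling of Conway/Radin.

For tilings by translates of finitely many tiles, the method excludes
diffraction with a density on any curved hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Two questions are treated below, and the answer to the first settles the second.
The first asks when the modulus of a twisted ergodic average is asymptotically
constant. The second asks whether a self-similar tiling can diffract on a
sphere. We describe both informally here and postpone the definitions to Section
\ref{Systems}.

\smallskip

Let $\RR^d$ act ergodically on $(\Om,m)$, and write $e(s)=\exp(2\pi i s)$. For a
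function $f$ on $\Om$, a window $\varphi$ and a frequency $\xi$, put
$$ (*)\qquad\qquad \axi f(\omega)=\int_{\RR^d}\varphi(x)\,e(-\xi\cdot x)\,
f(\omega-x)\dd x. $$
Lenz \cite{Lenz} uses such averages to calculate intensities of Bragg peaks. His
key observation is that for large windows $(*)$ approximates an eigenfunction.
Its squared modulus therefore becomes translation invariant, hence constant, and
the constant is the intensity of the peak. This is the Bombieri/Taylor formula.
For linearly repetitive systems he shows that the modulus converges uniformly
even when the averages themselves need not.

We carry this idea over to frequencies on a hypersurface with positive spectral
mass. There is no eigenfunction in that situation, and the averages tend to
zero. After normalization their modulus is still almost invariant in one
direction, the normal of the hypersurface. Theorem \ref{Constancy} in Section
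\ref{Beams} says that for self-similar tilings this single direction is enough
to make the modulus asymptotically constant. On the other hand, waves with
neighbouring frequencies interfere. So a constant modulus is incompatible with a
spectral measure that is spread along the hypersurface.

\smallskip

We now come to the problem for which this is needed.

\smallskip

In many substitution tilings the orientations of the tiles are uniformly
distributed in the rotation group. Planar examples are the pinwheel tiling
\cite{Rad1,Rad2}, generalized pinwheels of Sadun \cite{Sad} and the families of
Frettl\"oh \cite{Fre}. The best known spatial example is the quaquaversal tiling
of Conway/Radin \cite{CR}. The diffraction measure $\widehat\gamma$ of such a
tiling is rotation invariant \cite{MPS,Fre}, so its only possible Bragg peak is
at the origin. The natural substitute for a Bragg peak is a \emph{sharp ring},
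meaning a radius $r>0$ with
$$ (**)\qquad\qquad \widehat\gamma(\{\xi : |\xi|=r\})>0 . $$

Baake/Frettl\"oh/Grimm \cite{BFG} proposed to view these tilings and their higher
dimensional relatives as perfectly ordered analogues of a crystal powder. On
numerical grounds they predicted sharp rings for the pinwheel. Finding the rings
is Problem 2.3.1 in \cite{Adi}. Grimm/Deng \cite{GD} give further numerical
evidence and ask about the tilings of \cite{Sad,Fre}. Korfanty/Strungaru
\cite{KS} express the left hand side of $(**)$ through the autocorrelation; see
\cite{MS} for related recent work. We know of no published result that decides
whether self-similar order can produce $(**)$.

We treat the whole class, and the full dynamical spectrum rather than the
diffraction of one decoration. The results are as follows.
\begin{itemize}
\item In the plane, no primitive substitution with uniformly distributed
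orientations has a sharp ring (Theorem \ref{Rings} in Section \ref{Absence}).
Neither finite local complexity nor any arithmetic condition is assumed, and the
tiles may have fractal boundaries.
\item For $d\geq3$ the same holds if the tiles are convex polytopes and the
orientations have a spectral gap. In this case the intensity of a shell of width
$\delta$ is even $O(\delta^\alpha)$ (Theorem \ref{Holder} in Section
\ref{Radial}). In particular, the diffraction of the quaquaversal tiling has no
sharp rings and, away from the origin, has Hausdorff dimension larger than two
(Section \ref{Examples}).
\item If all tiles are translates of the prototiles, the spectrum is singular
with respect to surface measure on every hypersurface of non-vanishing curvature
(Theorem \ref{Rings} again).
\end{itemize}
The spectral gap is known for rotations with algebraic entries if $d=3$ or
$d\geq5$ \cite{BG,BS}. We have not been able to remove it as a hypothesis. We do
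not address the splitting of the continuous spectrum into its singular and
absolutely continuous parts.

Besides \cite{Lenz}, three known ideas enter. Pairs of parallel tiles are the
basis of Solomyak's work on eigenvalues and absence of mixing \cite{Sol}. That
the energy of a wave travels along straight rays is a basic principle of
semiclassical analysis. Finally, Lemma \ref{bilinear} is a stationary form of
the $L^4$ orthogonality of arcs used in planar Fourier restriction theory
\cite{Fef}.

\section{Substitution dynamical systems}\label{Systems}

This section fixes the setting and collects four preparatory lemmas. Throughout,
$d\geq2$, $B_s$ is the open ball of radius $s$ around the origin, and $C$ denotes
constants which may change from line to line. The group $K$ of allowed
orientations is either $\SO(d)$, the \emph{isotropic case}, or trivial, the
\emph{translational case}.

Let $\lambda>1$. The \emph{prototiles} $Q_1,\dots,Q_J\subset\RR^d$ are nonempty
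compact sets, each the closure of its interior and with boundary of Lebesgue
measure zero. A \emph{tile of level} $n\in\ZZ$ is a triple
$(j,R,z)\in\{1,\dots,J\}\times K\times\RR^d$, which occupies the set
$z+\lambda^nRQ_j$. We call $j$ its type and $R$ its orientation. Mirror images
are treated as separate types.

A \emph{substitution} divides each prototile into finitely many tiles of level
$-1$ with disjoint interiors. By rigid motions and scaling it divides every tile
of every level, and by iteration every tile has \emph{subtiles} of all lower
levels. We always make the following two assumptions.
\begin{itemize}
\item The substitution is \emph{primitive}: for some $p$, every tile of level $p$
has subtiles of level $0$ of all types.
\item The orientations are \emph{uniformly distributed}: for each prototile, the
distribution by volume of $(j,R)$ among its subtiles of level $-n$ converges
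weakly to $\pi\otimes\mathrm{Haar}_K$ as $n\to\infty$.
\end{itemize}
Here $\pi$ is the strictly positive probability vector given by the
Perron/Frobenius theorem. In the translational case the second assumption
follows from the first.

Let $\Om$ be the set of sequences $\omega=(\omega_n)_{n\in\ZZ}$, where $\omega_n$
is a tiling of $\RR^d$ by tiles of level $n$ and $\omega_{n-1}$ is its
subdivision. With the topology of local convergence of tiles, $\Om$ is a
nonempty compact metrizable space. Translations and $K$ act on it, and so does
the inflation $\Phi$ given by $(\Phi\omega)_n=\lambda\omega_{n-1}$. By
compactness, every tiling in the usual hull of the substitution has the form
$\omega_0$.

The next lemma is standard (compare \cite{Rad2}).

\begin{lemma}\label{measure}
There is exactly one translation invariant probability measure $m$ on $\Om$. It
is ergodic, and invariant under $K$ and $\Phi$. Almost surely the origin lies in
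the interior of a tile $\tau_n(\omega)\in\omega_n$ for each $n$, and these tiles
determine $\omega$. Type and orientation of $\tau_n$ have law
$\pi\otimes\mathrm{Haar}_K$. Given these, the origin is uniformly distributed in
$\tau_n$.
\end{lemma}
\begin{proof}
Invariant measures exist by compactness. For any of them, the intensity measure
of the tiles of level $n$ is translation invariant. Hence the origin is
uniformly distributed in its tile. As the boundaries of the prototiles are null
sets, $\tau_n$ contains a given ball with probability tending to one. So the
increasing tiles $\tau_n$ almost surely exhaust $\RR^d$ and determine $\omega$.

For every $l$, the law of type and orientation of $\tau_n$ is a mixture of
rotated copies of their distributions among the subtiles $l$ levels below a
prototile. Letting $l\to\infty$ identifies this law. Thus $m$ is unique, and the
remaining assertions follow from uniqueness.
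\end{proof}

For $f\in\LO$ we write $f^\omega(x)=T_xf(\omega)=f(\omega-x)$. Let $E$ be the
projection valued measure with $T_x=\int e(\zeta\cdot x)\dd E(\zeta)$, and let
$\sigma_f=\|E(\cdot)f\|^2$. The averages $(*)$ can be read in two ways:
\begin{equation}\label{twoways}
\axi f(\omega)=\widehat{\varphi f^\omega}(\xi),\qquad
\axi f=\int\widehat\varphi(\xi-\zeta)\dd E(\zeta)f .
\end{equation}
In particular, as a function on $\Om\times\RR^d$ the average has $L^2$-norm
$\|\varphi\|_2\|f\|$.

Let $H_n\subset\LO$ consist of the functions of $\tau_n(\omega)$, and let $P_n$
be the orthogonal projection onto $H_n$. The $H_n$ increase and have dense union.
The $P_n$ commute with rotations, and $P_0(f\circ\Phi^n)=(P_nf)\circ\Phi^n$. The
spectral measure of $f\circ\Phi^n$ is $\sigma_f$ dilated by $\lambda^n$.

\begin{definition}
A vector $t\neq0$ is a \emph{twin vector} if some tile has two subtiles $(j,R,z)$
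and $(j,R,z+t)$ of level $0$. A unit vector $\theta$ is \emph{admissible} if the
flow $(T_{s\theta})_{s\in\RR}$ is ergodic and the twin vectors together with
$\RR\theta$ generate a dense subgroup of $\RR^d$.
\end{definition}

\begin{lemma}\label{twins}
Twin vectors exist if $d=2$, and also if the prototiles are convex polytopes.
\end{lemma}
\begin{proof}
Consider a tile $\Sigma$ of large level $n$ and its subtiles of level $0$. For
$d=2$ their orientations relative to $\Sigma$ are products of $n$ commuting
rotations from a finite set. So there are polynomially many orientations but
exponentially many subtiles.

In the convex case choose faces $F_1\subset\dots\subset F_d=\Sigma$ with
$\dim F_i=i$. The face $F_{d-1}$ is covered by facets of subtiles, $F_{d-2}$ is
covered by facets of these facets, and so on. Thus $F_1$ is covered by subtiles
$\tau$ for which $\tau\cap F_i$ is an $i$-dimensional face of $\tau$ for every
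$i$. The number of these subtiles tends to infinity with $n$. Their orientations
map one of finitely many complete flags of subspaces to a fixed flag, and so
take boundedly many values.

In both cases two subtiles share type and orientation.
\end{proof}

\begin{lemma}\label{admissible}
{\rm (a)} In the isotropic case the maximal spectral type of $T$ contains a
rotation invariant measure. If there is a twin vector, every direction is
admissible.

{\rm (b)} In the translational case almost every direction is admissible.
\end{lemma}
\begin{proof}
Let $\mu$ be a finite measure of maximal spectral type. By Fubini's theorem
$\mu(\theta^\perp\setminus\{0\})=0$ for almost every $\theta$. For such $\theta$
the flow along $\theta$ is ergodic.

(a) As $m$ is rotation invariant, $\mu$ is equivalent to each of its rotations,
hence to their average. So all directional flows are ergodic. The twin vectors
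form a rotation invariant set, and a sphere generates $\RR^d$.

(b) By primitivity there are $d$ linearly independent twin vectors. Let $L$ be
the lattice they span. Then $L+\RR\theta$ is dense unless $\theta$ is orthogonal
to a nonzero vector of the dual lattice.
\end{proof}

Let $\varGamma\subset K$ be the group generated by the rotations $R^{-1}R'$,
where $R,R'$ are the orientations of two subtiles of type $1$ and level $0$ in a
common tile. Uniform distribution implies that $\varGamma$ is dense in $K$.

\begin{definition}
The substitution has a \emph{spectral gap} if there are $S_1,\dots,S_l\in\varGamma$
and $C$ with
$$ \Big\|u-\int_K u\Big\|^2\leq C\sum_{i=1}^l\|u(\,\cdot\,S_i)-u\|^2
\qquad\text{for all }u\in L^2(K). $$
\end{definition}

This holds trivially in the translational case. It never holds for $K=\SO(2)$.
There the following lemma will take its place.

\begin{lemma}\label{bilinear}
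Let $Z,Z'\in\LO$ have spectral measures with compact supports $F,F'$. Assume that
$F-F$ and $F'-F'$ lie in closed symmetric cones which meet only at $0$. Then
$$ \int_\Om|Z|^2|Z'|^2\dd m=\|Z\|^2\,\|Z'\|^2 . $$
\end{lemma}
\begin{proof}
For almost every $\omega$ the function $Z^\omega$ is a tempered distribution with
Fourier transform supported in $F$. This follows from the ergodic theorem and
from testing against a countable dense family of functions. Hence
$Y=|Z^\omega|^2$ is smooth, has polynomial growth, and $\widehat Y$ is supported
in $F-F$. The same applies to $Y'=|Z'^\omega|^2$.

There is $c$ with $|\zeta|+|\zeta'|\leq c|\zeta+\zeta'|$ for $\zeta,\zeta'$ in the
respective cones. Choose Schwartz functions $w\geq0$ and $\kappa$ such that
$\int w=1$, $\widehat w$ is supported in $B_1$, and $\widehat\kappa=1$ on
$B_{c+1}$. Put $w_t=t^{-d}w(\cdot/t)$, and define $\kappa_t$ likewise. The Fourier
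transforms of $(Y-Y*\kappa_t)Y'$ and of $(Y*\kappa_t)(Y'-Y'*\kappa_t)$ vanish near
the support of $\widehat{w_t}$. Therefore
$$ \int YY'w_t\dd x=\int(Y*\kappa_t)(tx)\,(Y'*\kappa_t)(tx)\,w(x)\dd x . $$

By the pointwise ergodic theorem, the measures $Y(tx)\dd x$ converge vaguely to
$\|Z\|^2\dd x$ as $t\to\infty$. Their mass on $B_s$ is at most $C(\omega)s^d$ for
$s,t\geq1$. So $(Y*\kappa_t)(tx)$ tends to $\|Z\|^2$ and is bounded by
$C(\omega)(1+|x|)^d$. Thus the right hand side tends to $\|Z\|^2\|Z'\|^2$. The
left hand side tends to $\int|Z|^2|Z'|^2\dd m$ by the ergodic theorem; if this
integral were infinite, it would tend to infinity by truncation.
\end{proof}

\section{A Bombieri/Taylor type result for beams}\label{Beams}

In this section we prove the constancy result announced in the introduction. By
self-similarity we may keep the window fixed and let the function oscillate
faster and faster. The sequences that arise are the following.

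\begin{definition}
A sequence of unit vectors $f_k\in\LO$ is a \emph{beam} in the direction $\theta$
if
\begin{itemize}
\item[(B1)] $\|f_k-P_0f_k\|\to0$,
\item[(B2)] $\int_{B_1}|T_xf_k|^2\dd x\to|B_1|$ in $L^1(\Om,m)$,
\item[(B3)] there are $\delta_k\to0$ with
$|(\zeta-\zeta')\cdot\theta|\leq\delta_k(1+|\zeta-\zeta'|)$ for all $\zeta,\zeta'$
in the support of $\sigma_{f_k}$.
\end{itemize}
The beam is \emph{exact} if these supports are compact and {\rm (B3)} holds with
$\delta_k|\zeta-\zeta'|$ on the right hand side.
\end{definition}

Fix $0<\rho\leq1/2$ such that every prototile contains a ball of radius $3\rho$.

\begin{theorem}\label{Constancy}
Let $(f_k)$ be a beam in an admissible direction. Assume that the substitution
has a spectral gap, or that $d=2$ and the beam is exact. Then, for every
$\varphi\in C_c^\infty(B_\rho)$,
$$ \lim_{k\to\infty}\int_{\RR^d}\int_\Om
\Big|\,|\axi f_k(\omega)|^2-\|\axi f_k\|^2\Big|\dd m(\omega)\dd\xi=0 . $$
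\end{theorem}

\textbf{Remark.} (a) Each of the two terms has integral $\|\varphi\|_2^2$. So the
theorem says that the intensity seen through a window agrees with the mean
intensity up to a small relative error.

(b) Ergodicity cannot simply be invoked as it is for a Bragg peak, because the
functions vary with $k$. For fixed $\xi$ they could concentrate on ever smaller
sets of orientations. The two alternative hypotheses serve to exclude this.

\medskip

We will use the theorem through the following corollary.

\begin{coro}\label{spread}
Under the assumptions of Theorem \ref{Constancy} there is, for every
$\eta\in\RR^d\setminus\{0\}$, a function $\chi\in L^1(\RR^d)$ with
$$ \liminf_{k\to\infty}\big\|\sigma_{f_k}*\big(\chi-\chi(\cdot-\eta)\big)\big\|_1>0 . $$
\end{coro}

The proofs are given at the end of the section, after two lemmas. In both lemmas
$(f_k)$ is a beam in an admissible direction $\theta$ and
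$\varphi\in C_c^\infty(B_\rho)$. We put $\varphi_v=\varphi(\cdot-v)$ and
$$ a_k(\omega,\xi)=|\axi f_k(\omega)| . $$
Translations act on the variable $\omega$. Norms of $a_k$ and related functions
are taken in $L^2(\Om\times\RR^d)$. By \eqref{twoways},
\begin{equation}\label{shift}
T_va_k(\omega,\cdot)=\big|\widehat{\varphi_vf_k^\omega}\big| .
\end{equation}

\begin{lemma}\label{invariance}
For every $v\in\RR^d$ we have $\|T_va_k-a_k\|\to0$.
\end{lemma}
\begin{proof}
The vectors $v$ with this property form a group $V$. It is closed, since
\eqref{shift} gives $\|T_va_k-a_k\|\leq\|\varphi_v-\varphi\|_2$. By admissibility
it suffices to show that $V$ contains $\RR\theta$ and all twin vectors.

\smallskip

Step 1: $\RR\theta\subset V$. For given $\xi$ let $\zeta_0$ be a point of the
support of $\sigma_{f_k}$ closest to $\xi$. Then $|\zeta-\zeta_0|\leq2|\zeta-\xi|$
on this support. By \eqref{twoways} and (B3),
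\begin{align*}
\big\|T_{s\theta}|\axi f_k|-|\axi f_k|\big\|^2
&\leq\big\|T_{s\theta}\axi f_k-e(s\,\zeta_0\cdot\theta)\axi f_k\big\|^2\\
&\leq(2\pi s\delta_k)^2\int|\widehat\varphi(\xi-\zeta)|^2(1+2|\xi-\zeta|)^2
\dd\sigma_{f_k}(\zeta).
\end{align*}
Integration over $\xi$ gives $\|T_{s\theta}a_k-a_k\|\leq C|s|\delta_k$.

\smallskip

Step 2: twin vectors belong to $V$. Let $v$ be a twin vector and put
$$ D_k(\omega)=\|T_va_k(\omega,\cdot)-a_k(\omega,\cdot)\|_{L^2(\RR^d)} . $$
Let $M_k(\omega)$ and $N_k(\omega)$ be the norms in $L^2(B_1)$ of $f_k^\omega$ and
of $(f_k-P_0f_k)^\omega$. By (B1) and (B2), $N_k\to0$ and $M_k\to|B_1|^{1/2}$ in
$\LO$.

Fix $0<\varepsilon<1/2$. Let $U$ be the set of $\omega$ such that
$B_\rho\subset\tau_0(\omega)$ and $\tau_0(\omega)+v'$ is a tile of $\omega_0$ for
some $v'$ with $|v'-v|<\varepsilon$. By Lemma \ref{measure}, $m(U)>0$. For
$\omega\in U$ the function $\varphi_{v'}(P_0f_k)^\omega$ is a translate of
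$\varphi\,(P_0f_k)^\omega$. So their Fourier transforms have the same modulus.
Plancherel's theorem and \eqref{shift} now give, on $U$,
\begin{align*}
D_k&\leq\|\varphi\,(f_k-P_0f_k)^\omega\|_2+\|\varphi_{v'}(f_k-P_0f_k)^\omega\|_2
+\|(\varphi_v-\varphi_{v'})f_k^\omega\|_2\\
&\leq C\,(N_k+T_vN_k+\varepsilon\,T_vM_k).
\end{align*}
Hence $m(U\cap\{D_k>C_0\varepsilon\})\to0$, with $C_0$ depending only on $\varphi$.

By Step 1, $T_{s\theta}D_k-D_k\to0$ in $\LO$. Therefore, for every $s$,
$$ m\big((U+s\theta)\cap\{D_k>2C_0\varepsilon\}\big)\to0 . $$
The union of the sets $U+s\theta$ with rational $s$ is invariant under the flow
along $\theta$ up to null sets. So it has full measure, and we infer
$m(\{D_k>2C_0\varepsilon\})\to0$. As $\varepsilon$ is arbitrary, $D_k\to0$ in
measure. Finally $D_k\leq C(M_k+T_vM_k)$, so the $D_k^2$ are uniformly
integrable. Thus $D_k\to0$ in $\LO$, which means $v\in V$.
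\end{proof}

Fix $p$ as in the definition of primitivity. In each type of tile of level $p$
mark one subtile of type $1$ and level $0$. Let $R(\omega)$ be the orientation of
the marked subtile of $\tau_p(\omega)$. It is Haar distributed, and
$R(S\omega)=SR(\omega)$ for $S\in K$.

\begin{lemma}\label{orientation}
There are $u_k\in L^2(K\times\RR^d)$ such that
$$ \|a_k(\omega,\xi)-u_k(R(\omega),\xi)\|\to0 $$
and $u_k(RS,\xi)-u_k(R,\xi)\to0$ in $L^2(K\times\RR^d)$ for every $S\in\varGamma$.
\end{lemma}
\begin{proof}
Put $b_k=|\axi P_0f_k|$. By (B1), $\|a_k-b_k\|\to0$, so Lemma \ref{invariance}
holds for $b_k$ too. Let $D$ be a ball of radius $\rho$ whose
$\rho$-neighbourhood lies in $Q_1$. If $(1,R,z)\in\omega_0$, the mean of
$T_xb_k(\omega,\xi)$ over $x\in z+RD$ involves only the values of
$(P_0f_k)^\omega$ on this tile. It therefore depends only on $R$ and $\xi$. Call
it $u_k(R,\xi)$.

The marked subtile of $\tau_p(\omega)$ lies in a fixed ball $B_s$. By Jensen's
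inequality and dominated convergence,
$$ \|b_k(\omega,\xi)-u_k(R(\omega),\xi)\|^2\leq
\frac1{|D|}\int_{B_s}\|T_xb_k-b_k\|^2\dd x\longrightarrow0 . $$
This is the first assertion. It holds, with the same $u_k$, for every larger $p$
and every marking.

Now take two subtiles of type $1$ and level $0$ in a common tile, whose level we
may assume to be large. Let $R_1,R_2$ be their orientations relative to that
tile. Marking first one and then the other, and using Lemma \ref{measure}, we
find $u_k(RR_1,\xi)-u_k(RR_2,\xi)\to0$ in $L^2(K\times\RR^d)$. This is the second
assertion for $S=R_1^{-1}R_2$, and such rotations generate $\varGamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Constancy}]
Assume first that there is a spectral gap. Apply its defining inequality to
$u_k(\cdot,\xi)$ and integrate over $\xi$. By Lemma \ref{orientation}, there are
functions $c_k$ of $\xi$ alone with $\|a_k-c_k\|\to0$. Hence $a_k^2-c_k^2\to0$ in
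$L^1(\Om\times\RR^d)$, and the claim follows.

It remains to treat $K=\SO(2)$ and an exact beam. Choose $S\in\varGamma$ with
$S\theta\neq\pm\theta$, and put $a_k'(\omega,\xi)=a_k(S\omega,\xi)$. Since $K$ is
Abelian, $R(S\omega)=R(\omega)S$. So Lemma \ref{orientation} gives
$\|a_k'-a_k\|\to0$. Define
$$ I_k(\xi)=\int_\Om a_k^2\dd m=\int_\Om a_k'^2\dd m,\qquad
\Delta_k(\xi)=\int_\Om|a_k^2-a_k'^2|\dd m . $$
Then $\int I_k\dd\xi=\|\varphi\|_2^2$ and $\int\Delta_k\dd\xi\to0$.

By exactness, differences of points in the support of $\sigma_{f_k}$ lie in the
cone $\{|\zeta\cdot\theta|\leq\delta_k|\z\,|\}$, where $\z$ stands for $\zeta$. In
the plane, this cone meets its image under $S^{\pm1}$ only at $0$ once $k$ is
large. So Lemma \ref{bilinear} applies to $\axi f_k$ and $(\axi f_k)\circ S$ and
yields $\int a_k^2a_k'^2\dd m=I_k^2$ for every $\xi$. The function
$y_k=\min\{a_k^2,a_k'^2\}$ therefore satisfies
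$$ \int y_k^2\dd m\leq I_k^2,\qquad\int y_k\dd m=I_k-\Delta_k/2 . $$
Consequently $\int(y_k-I_k)^2\dd m\leq I_k\Delta_k$, and
$$ \int_\Om|a_k^2-I_k|\dd m\leq\Delta_k+\sqrt{I_k\Delta_k} . $$
Integration over $\xi$ and the Cauchy/Schwarz inequality complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spread}]
Choose $\varphi\in C_c^\infty(B_{\rho/2})$ with $\|\varphi\|_2=1$, and
$v\in B_{\rho/2}$ with $\eta\cdot v\notin\ZZ$. Put
$\chi(y)=e(-y\cdot v)|\widehat\varphi(y)|^2$ and
$W_k=A^\xi_{\varphi_v}f_k\cdot\overline{\axi f_k}$. By \eqref{twoways},
$\int W_k\dd m=(\sigma_{f_k}*\chi)(\xi)$.

Apply Theorem \ref{Constancy} to the four windows $\varphi_v+i^l\varphi$. By
polarization, $W_k-\sigma_{f_k}*\chi\to0$ in $L^1(\Om\times\RR^d)$. As
$|W_k|=a_k\,T_va_k$, Lemma \ref{invariance} gives $\|W_k\|_1\to1$. Thus
$\|\sigma_{f_k}*\chi\|_1\to1$. On the other hand,
$$ 2\|\sigma_{f_k}*\chi\|_1\leq\big\|\sigma_{f_k}*(\chi-\chi(\cdot-\eta))\big\|_1
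+\|\chi+\chi(\cdot-\eta)\|_1 . $$
The last term is less than $2$, because $\widehat\varphi\neq0$ almost everywhere
and the phases of $\chi$ and $\chi(\cdot-\eta)$ differ by the factor
$e(\eta\cdot v)\neq1$.
\end{proof}

\section{Absence of sharp rings}\label{Absence}

We now show that spectral mass on a hypersurface produces an exact beam which
violates Corollary \ref{spread}. This leads to our main result.

\begin{theorem}\label{Rings}
{\rm (a)} In the isotropic case with $d=2$ we have $E(\{|\xi|=r\})=0$ for every
$r>0$.

{\rm (b)} The same holds in the isotropic case with $d\geq3$, provided the
substitution has a twin vector and a spectral gap.

{\rm (c)} In the translational case, let $X\subset\RR^d$ be an embedded $C^2$
hypersurface with nowhere vanishing Gaussian curvature. Then every spectral
measure $\sigma_f$ is singular with respect to the surface measure of $X$.
\end{theorem}

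\textbf{Remark.} Curvature cannot be dropped in (c). The product of the
Rudin/Shapiro tiling with a periodic tiling has a spectral measure which is
absolutely continuous on a line.

\medskip

For $\chi\in L^1(\RR^d)$ write
$\operatorname{osc}(\chi,\delta)=\sup_{|y|\leq\delta}\|\chi-\chi(\cdot-y)\|_1$.
This tends to zero with $\delta$.

\begin{lemma}\label{graph}
Let $\sigma$ be a probability measure on the graph of a $\delta$-Lipschitz
function over $\theta^\perp$, whose projection to $\theta^\perp$ has a density
$h$. Let $\sigma^s$ be its dilation by $s$, and let $\eta\in\theta^\perp$ be a
unit vector. Then
$$ \big\|\sigma^s*(\chi-\chi(\cdot-\eta))\big\|_1\leq
\|h-h(\cdot-\eta/s)\|_1\,\|\chi\|_1+\operatorname{osc}(\chi,\delta). $$
\end{lemma}
\begin{proof}
Slide each point along the dilated graph so that its projection moves by $\eta$.
The image of $\sigma^s$ differs from $\sigma^s$ by $\|h-h(\cdot-\eta/s)\|_1$ in
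total variation. Each point has moved by $\eta$ plus a vector of length at most
$\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rings}]
In (a) and (b) let $X$ be the sphere of radius $r$. Suppose that the assertion
fails. Then the maximal spectral type has a nonzero part $\mu$ which is
absolutely continuous with respect to surface measure on $X$. In (a) and (b)
this uses the rotation invariance in Lemma \ref{admissible}.

Some point of the support of $\mu$ has an admissible normal $\theta$. In (a) and
(b) every direction is admissible by Lemmas \ref{twins} and \ref{admissible}. In
(c) almost every direction is, and the Gauss map is a local diffeomorphism. Fix
a unit vector $\eta\perp\theta$.

Let $k\in\NN$. A small compact neighbourhood in $X$ of the chosen point lies on
the graph of a $(1/k)$-Lipschitz function over $\theta^\perp$. The normalized
restriction of $\mu$ to this neighbourhood is the spectral measure of a unit
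vector $g_k\in\LO$. Let $h_k$ be the density of its projection to $\theta^\perp$.
As $n\to\infty$, the three quantities
$$ \|g_k-P_ng_k\|,\qquad
\Big\|\frac1{|B_{\lambda^n}|}\int_{B_{\lambda^n}}|T_xg_k|^2\dd x-1\Big\|_{L^1(m)},
\qquad\|h_k-h_k(\cdot-\lambda^{-n}\eta)\|_1 $$
tend to zero, the second by the ergodic theorem. Choose $n_k$ for which all three
are below $1/k$.

Then $f_k=g_k\circ\Phi^{n_k}$ is an exact beam in the direction $\theta$. By Lemma
\ref{graph}, $\sigma_{f_k}*(\chi-\chi(\cdot-\eta))\to0$ in $L^1$ for every
$\chi\in L^1(\RR^d)$. This contradicts Corollary \ref{spread}.
\end{proof}

\section{H\"older continuity of the radial intensity}\label{Radial}

Under a spectral gap, Theorem \ref{Constancy} does not need an exact beam. It
then applies to thin shells as well as to spheres. In this section we use this
to gain a fixed factor at every scale.

\begin{theorem}\label{Holder}
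In the isotropic case, assume that the substitution has a twin vector and a
spectral gap. Then there is $\alpha>0$, and for every $r_1>0$ a constant $C$,
such that
$$ \sigma_g(\{r\leq|\xi|\leq r+\delta\})\leq C\,\delta^\alpha\,\|g\|^2 $$
for all rotation invariant $g\in H_0$, all $r\geq r_1$ and all $\delta>0$.
\end{theorem}

A rotation invariant element of $H_n$ amounts to one square integrable function
on each of the sets $\lambda^nQ_j$. Let $V_n(r)$ be the space of those for which
these functions solve
\begin{equation}\label{helmholtz}
\Delta u+4\pi^2r^2u=0
\end{equation}
in the interior. For $l\leq n$, the projection $P_l$ forms weighted averages of
the restrictions to subtiles of level $l$, moved to a common position. Hence
$P_lV_n(r)\subset V_l(r)$.

\begin{lemma}\label{contraction}
Under the assumptions of Theorem \ref{Holder} there are $N\in\NN$, $0<q<1$ and
$r_0$ such that $\|P_0f\|\leq q\|f\|$ for all $r\geq r_0$ and $f\in V_N(r)$.
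\end{lemma}
\begin{proof}
Suppose not. Take counterexamples for $N=3k$, $r_0=k$ and $q=1-1/k$, and compose
them with $\Phi^{2k}$. This gives unit vectors $F_k\in V_k(r_k)$ with
$r_k\geq k\lambda^{2k}$ such that $g_k=P_{-2k}F_k$ satisfies $\|F_k-g_k\|\to0$. We
will construct a beam from them.

By rotation invariance, $\int_\tau|g_k^\omega|^2\leq C|\tau|$ for every tile
$\tau\in\omega_{-2k}$. The prototiles have null boundaries. Hence
\begin{equation}\label{layer}
\int_{\{\operatorname{dist}(0,\,\partial\tau_{n_k})\leq s_k\}}|g_k|^2\dd m\to0
\qquad\text{whenever }\lambda^{-2k}\leq s_k=o(\lambda^{n_k}).
\end{equation}

Step 1: the spectrum lies near a sphere. Put $\ell=\lambda^{k/2}$. On each tile of
level $k$ choose a smooth function $0\leq\psi\leq1$ which vanishes within distance
$\ell$ of the boundary, equals $1$ beyond distance $3\ell$, and satisfies
$|\nabla\psi|\leq C/\ell$ and $|\Delta\psi|\leq C/\ell^2$. We regard $\psi$ as an
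element of $H_k$. By \eqref{layer}, $\|F_k-\psi F_k\|\to0$.

Let $u$ solve \eqref{helmholtz} with $r=r_k$ on such a tile. Caccioppoli's
inequality bounds the $L^2$-norm of $\nabla u$ on the support of $\psi$ by
$Cr_k\|u\|_2$. So
$$ \|(\Delta+4\pi^2r_k^2)(\psi u)\|_2=\|2\nabla\psi\cdot\nabla u+u\Delta\psi\|_2
\leq Cr_k\ell^{-1}\|u\|_2 . $$
Since $\big||\zeta|^2-r_k^2\big|\geq r_k\big||\zeta|-r_k\big|$, the spectral
theorem gives
$$ \int(|\zeta|-r_k)^2\dd\sigma_{\psi F_k}(\zeta)\leq C\ell^{-2}. $$
Thus $F_k'=E(\{||\zeta|-r_k|\leq\ell^{-1/2}\})F_k$ is rotation invariant, and
$\|F_k'-F_k\|\to0$.

\smallskip

Step 2: restriction to a cap. Fix a unit vector $\theta$ and a small $\delta>0$.
Take a smooth real function $c$ on the unit sphere, supported within distance
$\delta$ of $\theta$, such that $c^2$ has mean one. Extend it to an element of
$C_c^\infty(\RR^d)$ which is constant on rays for $1/2\leq|\zeta|\leq2$. Put
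$$ f_k=\int c(\zeta/r_k)\dd E(\zeta)\,F_k'/\|F_k'\| . $$
For large $k$ this is a unit vector. We claim that
\begin{equation}\label{local}
\|f_k-P_{-k}f_k\|\to0 .
\end{equation}
The multiplier $c(\cdot/r_k)$ acts along orbits by convolution with a kernel of
fixed $L^1$-norm. The part of this norm outside $B_{\lambda^{-2k}}$ tends to zero,
as $r_k\lambda^{-2k}\to\infty$. So $f_k$ differs by $o(1)$ from the convolution of
$g_k$ with the truncated kernel. This convolution is determined by
$\tau_{-k}(\omega)$ unless the origin is within $\lambda^{-2k}$ of
$\partial\tau_{-k}(\omega)$. Its norm on that exceptional set tends to zero by
\eqref{layer} with $s_k=2\lambda^{-2k}$. This proves \eqref{local}, and in
particular (B1).

\smallskip

Step 3: property (B2). Let $y_k=|P_{-k}f_k|^2$. Let $\bar y_k(\omega)$ be the mean
of $y_k^\omega$ over $\tau_{-k}(\omega)$; it depends only on type and orientation
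of this tile. The integrals of $y_k^\omega$ and $\bar y_k^\omega$ over $B_1$ differ
at most by the integral of their sum over the $C\lambda^{-k}$-neighbourhood of
$\partial B_1$. The expectation of this error tends to zero. In view of
\eqref{local}, it suffices to prove (B2) with $\bar y_k$ in place of $|f_k|^2$.

As $F_k'$ is rotation invariant, $\|f_k\circ S-f_k\|\leq\|c\circ S-c\|_\infty$ for
$S\in K$. Hence the $\bar y_k$, viewed as functions on $\{1,\dots,J\}\times K$, are
bounded in $L^1$ and equicontinuous in $L^1$ under left translation. So they form
a relatively compact set. This means that the functions
$\bar y_k\circ\Phi^{-k}$ lie in a compact subset of $L^1(\Om,m)$. The mean ergodic
theorem holds uniformly on compact sets, and $\int\bar y_k\dd m\to1$. Applying it
to the balls $B_{\lambda^k}$ and scaling back, we obtain (B2).

\smallskip

Step 4: conclusion. Let $\sigma$ be the probability measure with density $c^2$ on
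the unit sphere. Then $\sigma_{f_k}$ is a mixture of the dilations $\sigma^s$ with
$|s-r_k|\leq\lambda^{-k/4}$. On its support,
$$ |(\zeta-\zeta')\cdot\theta|\leq\delta|\zeta-\zeta'|+4\lambda^{-k/4}. $$
For a unit vector $\eta\perp\theta$, Lemma \ref{graph} gives
$$ \|\sigma_{f_k}*(\chi-\chi(\cdot-\eta))\|_1\leq
\varepsilon_k\|\chi\|_1+\operatorname{osc}(\chi,2\delta), $$
where $\varepsilon_k\to0$ does not depend on $\chi$.

Now let $\delta$ run through a sequence tending to zero, and for each $\delta$
choose $k$ sufficiently large. The resulting functions form a beam. Its direction
is admissible by Lemma \ref{admissible}, and it contradicts Corollary
\ref{spread}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Holder}]
By scaling, Lemma \ref{contraction} gives $\|P_lf\|\leq q\|f\|$ for
$f\in V_{l+N}(s)$ whenever $\lambda^ls\geq r_0$. Choose $0<\alpha\leq1$ with
$q^2\leq\lambda^{-\alpha N}$. Iteration yields
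\begin{equation}\label{decay}
\|P_0f\|^2\leq C\lambda^{-\alpha n}\|f\|^2\qquad\text{for }n\geq0,\
s\geq r_1/2,\ f\in V_n(s).
\end{equation}

Assume $\|g\|=1$. Let $\Sigma$ be a tile of level $n$, and let $g_\Sigma$ be the
function which $g$ defines on $\Sigma$, extended by zero. Then
$\|g_\Sigma\|_2^2\leq C|\Sigma|$. For a square integrable function $h$ on the sphere
$\{|\xi|=s\}$, with surface measure $\dd S$, put
$u(x)=\int e(\xi\cdot x)h(\xi)\dd S(\xi)$. Splitting the sphere into $2d$ graphs
and using Plancherel's theorem on hyperplanes gives
$\int_\Sigma|u|^2\leq C\lambda^n\|h\|_2^2$.

The function $u$ solves \eqref{helmholtz} with $r=s$. So it defines an element
$f\in V_n(s)$ which vanishes on tiles of the other types. Since
$\langle g,f\rangle=\langle g,P_0f\rangle$, \eqref{decay} implies
$$ \Big|\int_\Sigma g_\Sigma\overline u\Big|^2\leq
C|\Sigma|\lambda^{-\alpha n}\int_\Sigma|u|^2 . $$
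Taking the supremum over $h$, we find
\begin{equation}\label{sphere}
\int_{|\xi|=s}|\widehat{g_\Sigma}|^2\dd S\leq C|\Sigma|\lambda^{(1-\alpha)n}
\qquad\text{for }s\geq r_1/2 .
\end{equation}

It remains to pass from single tiles to $\sigma_g$. Let $w$ be as in the proof of
Lemma \ref{bilinear}. Define $\kappa$ by letting $\widehat\kappa$ be the
convolution of $\lambda^{nd}w(\lambda^n\cdot)$ with the characteristic function of
$\{||\xi|-r|\leq2\lambda^{-n}\}$. Then $\kappa$ is supported in $B_{\lambda^n}$, and
$$ 0\leq\widehat\kappa(\xi)\leq C\big(1+\lambda^n\big||\xi|-r\big|\big)^{-1}. $$
Moreover, $\widehat\kappa\geq\int_{B_1}w>0$ on $\{||\xi|-r|\leq\lambda^{-n}\}$.

In the sum $g^\omega*\kappa=\sum_{\Sigma\in\omega_n}g_\Sigma*\kappa$ only boundedly
many terms are nonzero at any point. Averaging its squared modulus over large
balls gives
$$ \int|\widehat\kappa|^2\dd\sigma_g\leq
C\sup_\Sigma\frac1{|\Sigma|}\int|\widehat{g_\Sigma}|^2|\widehat\kappa|^2\dd\xi
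\leq C\lambda^{-\alpha n}+C\lambda^{-2n}. $$
Here we used \eqref{sphere} for $|\xi|\geq r_1/2$ and Plancherel's theorem for
$|\xi|<r_1/2$. This proves the assertion for $\delta=\lambda^{-n}$, and hence for
all $\delta$.
\end{proof}

\section{Diffraction and examples}\label{Examples}

In this last section we restate the results for diffraction measures and apply
them to the tilings from the introduction.

A \emph{decoration} assigns a finite complex measure to each prototile, for
instance a unit mass at a control point. Placing the corresponding copy on every
tile of $\omega_0$ gives a translation bounded measure $\nu^\omega$. These measures
form a uniquely ergodic factor of $\Om$. So they share an autocorrelation
$\gamma$ and a diffraction measure $\widehat\gamma$. For $\psi\in C_c(\RR^d)$ put
$f_\psi(\omega)=(\psi*\nu^\omega)(0)$. Dworkin's identity, in the form given in
\cite{BL,Lenz}, states that
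\begin{equation}\label{dworkin}
\sigma_{f_\psi}=|\widehat\psi|^2\,\widehat\gamma .
\end{equation}

\begin{coro}\label{diffraction}
{\rm (a)} Under the assumptions of Theorem \ref{Rings} {\rm (a)} or {\rm (b)}, no
decoration has a sharp ring.

{\rm (b)} Under the assumptions of Theorem \ref{Holder}, let the decoration have
its support in the interiors of the prototiles. Then
$\widehat\gamma(\{r\leq|\xi|\leq r+\delta\})\leq C\delta^\alpha$ for
$0<\delta\leq1$, locally uniformly in $r>0$. Moreover, $\widehat\gamma$ vanishes on
every Borel subset of $\RR^d\setminus\{0\}$ of Hausdorff dimension less than
$d-1+\alpha$.
\end{coro}
\begin{proof}
Choose $\psi\geq0$ radial, with integral one and small support. Then
$|\widehat\psi|\geq1/2$ on any prescribed ball, and (a) follows from
\eqref{dworkin}.

In (b) the function $f_\psi$ is rotation invariant, and it belongs to $H_0$ if the
support of $\psi$ is small enough. So Theorem \ref{Holder} gives the first claim.
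By rotation invariance of $\widehat\gamma$, a ball of radius $\delta$ around
$\xi\neq0$ then has mass $O(\delta^{d-1+\alpha})$, locally uniformly in $\xi$. This
gives the second claim.
\end{proof}

\subsection{Tilings of the plane}
Suppose that a primitive planar substitution produces two tiles of the same type
and level whose orientations differ by an irrational multiple of $\pi$. Then the
orientations are uniformly distributed \cite{Rad2,Fre}, and Corollary
\ref{diffraction} (a) applies with no further condition.

This covers the tilings with statistical circular symmetry in \cite{Fre},
including the tipi tilings. It also covers those tilings of \cite{Sad} which have
finitely many sizes and infinitely many orientations. These are the examples
asked about in \cite{GD}. The pinwheel tiling is one member of the class. So the
maxima computed in \cite{BFG,GD} do not become rings of positive intensity in the
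infinite volume limit.

\subsection{The quaquaversal tiling}
Let $d=3$ or $d\geq5$. Consider finitely many rotations with algebraic entries
which generate a dense subgroup of $\SO(d)$. They satisfy the inequality in our
definition of a spectral gap. This is due to Bourgain/Gamburd \cite{BG} for $d=3$
and to Benoist/de Saxc\'e \cite{BS} in general. Also, every dense subgroup of
$\SO(d)$, $d\geq3$, contains a finitely generated dense subgroup \cite{BrG}.

Together with Lemma \ref{twins}, this shows that both parts of Corollary
\ref{diffraction} hold in these dimensions for every isotropic substitution by
convex polytopes whose rotations have algebraic entries.

The quaquaversal substitution divides a triangular prism into eight copies of
half the size. Its rotations are products of rotations by $\pi/2$ and $\pi/3$
about coordinate axes, and its orientations are uniformly distributed \cite{CR}.
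We arrive at the following.

\begin{coro}
The dynamical spectrum of the quaquaversal tiling gives no mass to any sphere
$\{|\xi|=r\}$ with $r>0$. There is $\alpha>0$ such that, for every interior control
point, the radial distribution of the diffraction measure is locally
$\alpha$-H\"older continuous on $(0,\infty)$. Away from the origin this measure has
Hausdorff dimension at least $2+\alpha$.
\end{coro}

Our proof of Lemma \ref{contraction} is indirect and gives no value for $\alpha$.

% Typesetting note: the macro \z in the proof of Theorem 1 is \zeta;
% add \newcommand{\z}{\zeta} to the preamble.

\end{document}
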